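# The stochastic Cahn–Hilliard equation comes down from infinity in the full subcritical regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional conservative stochastic Cahn–Hilliard equation on the torus (Model B, the conservative $\Phi^4_3$ dynamics) is globally well-posed. Solutions obey a bound that depends on the initial datum only through its mean, with the sharp rate $t^{-1/2}$. The bound is pathwise and holds in the full subcritical regime, in dimensions $d\le7$. We follow Moinat and Weber in regularising the equation at a solution-dependent scale. Their maximum principle is unavailable here. We replace it by a large-scale regularity theory, obtained by comparison with the porous medium equation.

## 1. Introduction

Let $\mathbb T^d=(\mathbb R/\mathbb Z)^d$, $L=\partial_t+\Delta^2$ and $a\in\mathbb R$. We study
$$Lu=\Delta(u^3+au)+\zeta .\tag{1.1}$$
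The main case is $d=3$ and $\zeta=\sqrt2\,\mathrm{div}\,\xi$, where $\xi$ is a vector-valued space-time white noise. This is Model B of Hohenberg and Halperin [HH], the basic continuum model of phase separation with thermal noise. Its solutions have regularity just below $-1/2$, so the cube must be renormalised.

### Previous results

- When solutions are functions, global well-posedness goes back to Da Prato–Debussche [DD] and Cardon-Weber [CW].
- For conservative noise in $d=2$, it was proved by Röckner, Yang and Zhu [RYZ]; see also Yamazaki [Y]. There the regularity is just below $0$ and Wick renormalisation suffices.
- For conservative noise in $d=3$, regularity structures give local solutions [H1, H2]. For white noise in $d=4,5$, Ghafari [Gh] constructs local paracontrolled solutions and leaves global existence open.

To our knowledge, global existence was open in the three cases of the last item.

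For the non-conservative $\Phi^4$ equation, a priori bounds are known in $d=3$ [MoW, GH, MW] and in the full subcritical regime [CMW]. Chevyrev and Gubinelli [CG] extended them to a large class of locally coercive equations. Global results also exist for several second-order equations without damping [ES, SS, BCHZ].

None of these results covers (1.1). The operator $\Delta^2$ has no maximum principle, and it destroys the $L^p$ energy estimates with large $p$ used in [MoW]; these obstructions are discussed in [Y]. Local coercivity fails as well, because every constant solves the noiseless equation.

### New results

**Theorem A.** *Let $d=3$ and $\zeta=\sqrt2\,\mathrm{div}\,\xi$, or let $d\in\{4,5\}$ and let $\zeta$ be space-time white noise. Let $\eta\in(-1,-\frac12)$.*

1. *Almost surely, for every $u_0\in\mathcal C^\eta(\mathbb T^d)$, the renormalised solution of (1.1) exists for all time.*
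2. *In the conservative case, let $m=\int u_0$ and $p\in(0,1)$. There are a constant $C$ and random variables $Y_t$, not depending on $u_0$, such that*
$$\|u(t)\|_{\mathcal C^\eta}\le C(t^{-1/2}+|m|)+Y_t,\qquad \sup_{t>0}\mathbb E\exp(Y_t^p)<\infty .$$
*For each $m$, the dynamics has an invariant probability measure on fields of mean $m$.*

This follows from a pathwise theorem. Write $u=\Phi+b+w$, where $\Phi+b$ solves the linear equation, $b$ is smooth, and $\Phi$ has regularity $\kappa-1$. The equation is subcritical exactly when $\kappa>0$. The remainder formally solves
$$Lw=\Delta\big((\Phi+b+w)^3+a(\Phi+b+w)\big).\tag{1.2}$$
Models, their size $M\ge1$, and solutions are defined in Section 2.

**Theorem B.** *Let $d\le7$, let $\kappa\in(0,1)$ be irrational, and put $\alpha=\min(0,3\kappa-1)$. Consider any admissible model satisfying (2.1), and any solution of (1.2) on $(0,T)$ with mean $m$. Then, for $0<t<T$,*
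$$\|w(t)\|_{\mathcal C^\alpha}\le C\Big(t^{-1/2}+|m|+M^{1/\kappa}(\log 2M)^{4/\kappa^2}\Big).$$
*Here $\mathcal C^0$ means $L^\infty$, and $C$ depends only on $d,\kappa,a$, the kernel, and the constant $C_0$ in (2.1). In particular, the local solution started from any $w_0\in\mathcal C^\eta$, $\eta>-1$, is global.*

Irrationality only excludes integer homogeneities, and can be arranged by lowering $\kappa$ slightly. Our substitute for the maximum principle is the following estimate.

**Theorem C.** *Let $d\le7$. Suppose $v,g$ are smooth on $[0,T]\times\mathbb T^d$ and $Lv=\Delta(v^3+g)$. Write $m=\int v$ and $\|g\|=\sup|g|$. Then*
$$\|v(t)\|_{L^\infty}\le C_d\Big(1+t^{-1/2}+|m|+\big(\|g\|\log(2+\|g\|)\big)^{1/3}\Big).$$

The exponent $1/3$ is the scale-invariant one, and this is what lets us reach every $\kappa>0$.

The rate $t^{-1/2}$ is sharp, although scaling suggests $t^{-1/4}$. Take $g=0$ and $v(0)=N\cos2\pi x_1$ with $N\ge1$. The energy decreases, so $\int v^4\lesssim N^4$. The equation then gives $|\frac{d}{dt}\int v\cos2\pi x_1|\lesssim N^3$. Hence this Fourier coefficient stays above $N/4$ for a time of order $N^{-2}$.

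### Method

The strategy is that of Moinat and Weber [MW]. Below the scale $\lambda\approx1/|w|$ the nonlinearity is a perturbation. Mollifying near that scale gives the deterministic equation with a small error, to which one applies a large-scale estimate.

For the large-scale estimate we use that, above the scale $\lambda$, the Cahn–Hilliard equation is close to the porous medium equation $\partial_tv=\Delta v^3$. This singular limit is known; see for example [FKY]. We transfer the regularity of the limit equation down to the scale $\lambda$ by the compactness method of Avellaneda and Lin [AL], with a degenerate/non-degenerate alternative in the style of DiBenedetto. Each scale contributes an error of order $\|g\|$, which produces the logarithm. Subcriticality gains a power and absorbs it.

## 2. Setting

We use the standard framework of [H1] and list the properties we need.

**Test functions.** For $z=(t,x)$ let $\|z\|=\max(|t|^{1/4},|x|)$, and let $|k|_{\mathfrak s}=4k_0+k_1+\dots+k_d$. Define the past cylinders
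$$P_r(z)=\{z':t'\le t,\ \|z'-z\|\le r\},\qquad P_r=P_r(0).$$
Set $\varphi^r(t,x)=r^{-d-4}\varphi(t/r^4,x/r)$ and $\varphi^r_z=\varphi^r(\cdot-z)$. Let $\mathcal B$ be the set of smooth $\varphi$ supported in $P_1$ with $\|\varphi\|_{C^4}\le1$. For a distribution $H$ put
$$[H]_{z,r}=\sup_{\varphi\in\mathcal B}|H(\varphi_z^r)|.$$
We write $[H]'_{z,r}$ for the same supremum restricted to $\|\varphi\|_{C^5}\le1$.

**Kernel.** Fix a truncation $G$ of the fundamental solution of $L$ as in [H1, Section 5], supported in $\{t\ge0,\|z\|\le\frac12\}$. Then $LG=\delta+S$, where $S$ is smooth and supported in the same set. Also $G=\sum_{n\ge0}G_n$, where $G_n$ is supported in $\{t\ge0,\|z\|\le2^{-n}\}$ and $|\partial^kG_n|\lesssim2^{n(d+|k|_{\mathfrak s})}$. The kernel $K=\Delta G$ gains two derivatives.

**Symbols.** Let $\mathcal W$ be the smallest set that contains the monomials $X^k$, and contains $\mathcal I(\tau_1\tau_2\tau_3)$ whenever $\tau_1,\tau_2,\tau_3\in\mathcal W\cup\{\Xi\}$ are not all monomials. We set $\mathcal I(X^k)=0$. Homogeneities add under products, and
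$$|\Xi|=\kappa-1,\qquad|X^k|=|k|_{\mathfrak s},\qquad|\mathcal I\tau|=|\tau|+2 .$$
The model space $\mathcal T$ is the finite-dimensional span of all products $\tau_1\tau_2\tau_3$ of homogeneity below $6$. The lowest homogeneities in $\mathcal W$, in $\mathcal W\cup\{\Xi\}$ and in $\mathcal T$ are $\alpha$, $\kappa-1$ and $3\kappa-3$ respectively. We write $\pi_{<\beta}$ and $\pi_{\ge\beta}$ for the projections by homogeneity, and $n(\tau)$ for the number of occurrences of $\Xi$ in $\tau$.

**Models.** An admissible, spatially periodic model $(\Pi,\Gamma)$ is canonical on polynomials and has the following properties.

- $\Pi_z\Gamma_{zz'}=\Pi_{z'}$ and $\Pi_z\Xi=\Phi$.
- $\Gamma_{zz'}$ is multiplicative and fixes $\Xi$, and $\Gamma_{zz'}\tau-\tau$ has lower homogeneity than $\tau$.
- $\Gamma_{zz'}\mathcal I\tau-\mathcal I\Gamma_{zz'}\tau$ is a polynomial.
- $\Pi_z\mathcal I\tau-K*\Pi_z\tau$ is a polynomial of scaled degree below $|\mathcal I\tau|$.

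Given $M\ge1$, define for $V=\sum V_\tau\tau$
$$|V|_r=\sum_\tau|V_\tau|\,M^{n(\tau)}r^{|\tau|}.$$
Then $|VV'|_r\le|V|_r|V'|_r$ and $|\mathcal IV|_r\le r^2|V|_r$. We assume that, for base points with times in $(0,T)$ and $\|z-z'\|\le r\le1$,
$$[\Pi_zV]_{z,r}\le C_0|V|_r,\qquad|\Gamma_{zz'}V|_r\le C_0|V|_r,\qquad\|b\|_{C^2}\le M.\tag{2.1}$$

For finite $T$, every model satisfies (2.1) with a universal $C_0$. Indeed, $\Gamma$ never increases $n$, and its $n$-preserving part does not depend on the model. So one may take for $M$ the maximum of $1$, $\|b\|_{C^2}$, the $n(\tau)$-th roots of the model norms of $\Pi\tau$, and the $(n(\tau)-n(\tau'))$-th roots of the model norms of the coefficients of $\tau'$ in $\Gamma\tau$. Only roots of positive order are included.

**Solutions.** For a compact interval $J$ and a periodic $V:J\times\mathbb R^d\to\pi_{<\beta}\mathcal T$, set
$$\|V\|_{\beta,\lambda,J}=\sup_z|V(z)|_\lambda+\sup_{\|z-z'\|\le r\le\lambda}(\lambda/r)^\beta\,|V(z)-\Gamma_{zz'}V(z')|_r .$$
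We write $V\in\mathcal D^\beta$ if $\|V\|_{\beta,1,J}<\infty$ for all compact $J\subset(0,T)$. For $\beta>0$, the reconstruction $\mathcal RV$ is the unique distribution with $[\mathcal RV-\Pi_zV(z)]_{z,r}=O(r^\beta)$ locally uniformly [H1, Theorem 3.10].

Fix $\gamma=2-\kappa\in(1,2)$. For $W\in\mathcal D^\gamma$ with values in the span of $\mathcal W$, put
$$\Theta=\Xi+b\mathbf 1+\nabla b\cdot X,\qquad U=\Theta+W,\qquad F=\pi_{<\kappa}(U^3+aU),\qquad\bar F=\pi_{<\gamma-2}F .$$
Let $w=\mathcal RW$ and $f=\mathcal RF$. We call $W$ a *solution of (1.2)* on $(0,T)$ if
$$\bar W:=W-\mathcal I\bar F\ \text{ is polynomial-valued},\qquad Lw=\Delta f\ \text{ in distributions}.\tag{2.2}$$
Since $\gamma<2$, we have $\bar W=W_{\mathbf 1}\mathbf 1+W_X\cdot X$, with spatial monomials only. The spatial mean $m$ of $w$ is constant in time. The local solutions of [H1] satisfy (2.2); see Section 5.

## 3. Large scales: proof of Theorem C

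In this section we use second-order cylinders $Q_r=(-r^2,0)\times B_r$, and $\langle\cdot\rangle_r$ is the average over $Q_r$. We consider smooth solutions of
$$\partial_tv+h^2\Delta^2v=\Delta(v^3+g).\tag{3.1}$$
The rescaling $v(r^2t,rx)$ replaces $h$ by $h/r$ and does not increase $\|g\|$. For $c\in\mathbb R$ define the excess
$$E(r,c)=\big\langle(v-c)^2+(v-c)^4\big\rangle_r^{1/2}.$$
We often use
$$(s^3-s'^3)(s-s')\simeq s'^2(s-s')^2+(s-s')^4.\tag{3.2}$$

Regard $B_1$ as a subset of $\mathbb T'=(\mathbb R/4\mathbb Z)^d$. Fix a smooth $\chi$ on $[-1,0]\times\mathbb T'$ that equals $1$ on $Q_{3/4}$ and is supported in $\overline{Q_{7/8}}$. The Aubin–Lions lemma [Si, Corollary 4] gives the following.

**(AL)** Let $q\in\{2,4\}$. Suppose $f_n\rightharpoonup f$ in $L^q((-1,0)\times\mathbb T')$, and $\partial_tf_n$ is bounded in $L^1_tW^{-k,q}_x$ for some $k$. Then $(1-\Delta)^{-1}f_n\to(1-\Delta)^{-1}f$ strongly in $L^q_tW^{1,q}_x$.

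### 3.1 Two preliminary lemmas

**Lemma 3.1.** *Suppose $\partial_ty+h^2\Delta^2y=\Delta p$ in $Q_{7/8}$, with $y\in L^4_tC^k_x$ and $p\in L^{4/3}_tC^k_x$ for all $k$. Let $\psi=(1-\Delta)^{-1}(\chi y)$ on $\mathbb T'$. Then*
$$\int\chi^2yp\lesssim\int_{Q_{7/8}}\Big((|y|+|p|)(|\psi|+|\nabla\psi|)+h^2y^2\Big).$$

*Proof.* Differentiating $\frac12\|\chi y\|_{H^{-1}}^2$ and integrating in time gives
$$0\le\int\Big(y\psi\,\partial_t\chi+p\,\Delta(\chi\psi)-h^2y\,\Delta^2(\chi\psi)\Big).$$
Since $\Delta\psi=\psi-\chi y$, we have $\Delta(\chi\psi)=-\chi^2y+O(|\psi|+|\nabla\psi|)$. The commutator $[\Delta^2,\chi]$ has order three. So at each time
$$\int y\,\Delta^2(\chi\psi)\ge\|\nabla\Delta\psi\|_{L^2}^2-C\|y\|_{L^2(B_{7/8})}\|\psi\|_{H^3}\ge-C'\|y\|^2_{L^2(B_{7/8})}.\qquad\square$$

We quote one nonlinear regularity theorem [DiB, L]. It requires no sign condition.

**(PME)** Let $v$ be a bounded weak solution of $\partial_tv=\Delta v^3$ in $Q_{1/4}$, so that $v\in C_tL^2_x$ and $\nabla(|v|v)\in L^2$. Then $v$ is continuous on $\overline{Q_{1/8}}$, with a modulus depending only on $d$ and $\sup|v|$.

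We need to extend this to distributional solutions.

**Lemma 3.2.** *Suppose $\langle v^4\rangle_1\le\Lambda$ and $\partial_tv=\Delta v^3$ in distributions on $Q_1$. Then $v$ is continuous on $\overline{Q_{1/8}}$, with a bound and a modulus depending only on $d$ and $\Lambda$.*

*Proof.* We approximate $v$ by bounded weak solutions. Take $\varphi_0\in C^\infty(\mathbb T')$ of integral $1$, supported outside $\overline{B_1}$, and set $\tilde v=\chi v-\varphi_0\int\chi v\,dx$. This function lies in $L^4$, has spatial mean zero, and vanishes near $t=-1$. Moreover $\partial_t\tilde v\in L^{4/3}_tW^{-2,4/3}_x$. Hence
$$\partial_t\tilde v=\Delta(\tilde v^3+\tilde g)\quad\text{for some }\tilde g\in L^{4/3},\qquad\Delta\tilde g=0\ \text{ in }Q_{3/4}.$$
Mollify $\tilde g$ using only its past values. This gives smooth $g_k\to\tilde g$ in $L^{4/3}$ with $\Delta g_k=0$ in $Q_{1/2}$.

Let $v_k$ be the bounded weak solution of $\partial_tv_k=\Delta v_k^3+\Delta g_k$ on $\mathbb T'$ with $v_k(-1)=0$. It is constructed in the usual way, as a strong limit of smooth solutions with $v^3$ replaced by $v^3+\nu v$; see [V, Chapter 5]. Test the equation for $v_k-\tilde v$ with $(-\Delta)^{-1}(v_k-\tilde v)$, which is justified by spatial mollification. By (3.2),
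$$\|v_k-\tilde v\|_{L^4}^3\lesssim\|g_k-\tilde g\|_{L^{4/3}}\to0.$$

In $Q_{1/2}$ the $v_k$ solve the unforced equation, and Moser iteration bounds them. To recall it, let $I(q,r)=\int_{Q_r}(1+|v_k|^{q+2})$ and $\vartheta=1+2/d$. Test the smooth approximations with $|v|^{q-2}v$ times a squared cutoff, and use the parabolic Sobolev inequality. For $q\ge2$ and $\frac14\le r'<r\le\frac12$ this gives
$$I(\vartheta q,r')\le\big(Cq^C(r-r')^{-2}I(q,r)\big)^\vartheta .$$
Iterating from $q=2$ bounds $\sup_{Q_{1/4}}|v_k|$ in terms of $\Lambda$, for large $k$. Now apply (PME) and let $k\to\infty$. $\square$

### 3.2 Flatness and its improvement

**Lemma 3.3.** *For every $\Lambda\ge1$ there is $\Lambda'\ge1$ with the following property. For every $e>0$ there are $0<\varepsilon_0\le\theta_0\le\frac18$ such that, if $v$ solves (3.1) in $Q_1$ with $\langle v^4\rangle_1\le\Lambda$ and $h,\|g\|\le\varepsilon_0$, then $E(\theta_0,c)\le e$ for some $|c|\le\Lambda'$.*

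*Proof.* Choose $\Lambda'$ and $\theta_0$ so that every solution in Lemma 3.2 satisfies $|v(0)|\le\Lambda'$ and $E(\theta_0,v(0))\le e/2$. It suffices to show that any sequence $v_n$ as in the statement, with $h_n,\|g_n\|\to0$, has a subsequence converging strongly in $L^4(Q_{3/4})$ to a solution of the porous medium equation there. (Lemma 3.2 applies on $Q_{3/4}$ after rescaling, and we take $\Lambda',\theta_0$ from that version.)

Pass to a subsequence with $v_n\rightharpoonup v$ in $L^4$ and $v_n^3\rightharpoonup p$ in $L^{4/3}$. Then $\partial_tv=\Delta p$. Let $v^\sigma,p^\sigma$ be spatial mollifications. Apply Lemma 3.1 to the pair
$$v_n-v^\sigma,\qquad v_n^3+g_n-p^\sigma-h_n^2\Delta v^\sigma .$$
Hölder's inequality and (AL) with $q=4$ give
$$\limsup_n\int\chi^2(v_n-v^\sigma)(v_n^3-p^\sigma)\le C_\Lambda\|\chi(v-v^\sigma)\|_{L^4}.$$
Expand the product and let $\sigma\to0$. We obtain $\limsup\int\chi^2v_n^4\le\int\chi^2vp$, and therefore
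$$\limsup_n\int\chi^2(v_n^3-v^3)(v_n-v)\le0 .$$
By (3.2), $v_n\to v$ in $L^4(Q_{3/4})$, and $p=v^3$ there. $\square$

**Lemma 3.4.** *For every $\Lambda'\ge1$ there are $C_2\ge1$ and $0<\varepsilon_1\le\theta_1\le\frac18$ with the following property. Suppose $v$ solves (3.1) in $Q_1$, and for some $c$ and $e>0$,*
$$\tfrac14\le|c|\le\Lambda'+1,\qquad E(1,c)\le e\le\varepsilon_1,\qquad h\le\varepsilon_1,\qquad\|g\|\le\varepsilon_1e .$$
*Then $E(\theta_1,c')\le e/2$ for some $c'$ with $|c'-c|\le C_2e$.*

*Proof.* For $c$ in the given range, solutions of $\partial_tZ=3c^2\Delta Z$ with $\langle Z^2\rangle_1\le1$ satisfy $|Z|+|\nabla Z|+|\partial_tZ|\le C_2$ on $Q_{1/2}$. Put $\theta_1=1/(8C_2)$.

Suppose the claim fails for $\varepsilon_1=1/n$, with data $v_n,g_n,h_n,c_n,e_n$. We may assume $c_n\to c$. The functions $Z_n=(v_n-c_n)/e_n$ satisfy $\langle Z_n^2+e_n^2Z_n^4\rangle_1\le1$ and
$$\partial_tZ_n+h_n^2\Delta^2Z_n=\Delta\big(\beta_n(Z_n)+g_n/e_n\big),\qquad\beta_n(s)=3c_n^2s+3c_ne_ns^2+e_n^2s^3 .$$
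Along a subsequence, $Z_n\rightharpoonup Z$ in $L^2$. We have $e_nZ_n^2\to0$ in $L^1$ and $\|e_n^2Z_n^3\|_{L^{4/3}}\lesssim e_n^{1/2}$. Hence $\partial_tZ=3c^2\Delta Z$, and $Z$ is smooth on $\overline{Q_{7/8}}$.

On $Q_{7/8}$, the difference $y_n=Z_n-Z$ satisfies the equation of Lemma 3.1 with
$$p_n=\beta_n(Z_n)-\beta_n(Z)+o(1),$$
where $o(1)$ is uniform. Since $c\ne0$, (3.2) shows for large $n$ that $\beta_n(Z_n)-\beta_n(Z)$ equals $y_n$ times a factor comparable to $1+e_n^2y_n^2$. With $\psi_n=(1-\Delta)^{-1}(\chi y_n)$, Lemma 3.1 gives
$$\int\chi^2(y_n^2+e_n^2y_n^4)\lesssim\|\psi_n\|_{L^2H^1}+\|e_n^{1/2}y_n\|_{L^4}^3\,\|e_n^{1/2}\psi_n\|_{L^4W^{1,4}}+o(1).$$
Now $\chi y_n\rightharpoonup0$ in $L^2$ and $e_n^{1/2}\chi y_n\rightharpoonup0$ in $L^4$. By (AL), the right side tends to zero.

Set $c_n'=c_n+e_nZ(0)$. Then
$$\limsup_ne_n^{-1}E(\theta_1,c_n')\le\sup_{Q_{\theta_1}}|Z-Z(0)|\le\tfrac14,$$
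which is a contradiction. $\square$

**Proposition 3.5.** *For every $\Lambda\ge1$ there are $\delta_1>0$ and $C_1$ such that the following holds. If $v$ solves (3.1) in $Q_1$ with $0<h\le\frac12$, $\langle v^4\rangle_1\le\Lambda$ and $\|g\|\log(1/h)\le\delta_1$, then $\langle v^4\rangle_h\le C_1$.*

*Proof.* Take $\Lambda'$ from Lemma 3.3, and then $C_2,\varepsilon_1,\theta_1$ from Lemma 3.4. Set $e=\min(\varepsilon_1/2,\,1/(16C_2))$ and take the corresponding $\varepsilon_0,\theta_0$. Choose $\delta_1$ so small that $C_2\delta_1/\varepsilon_1\le\frac18$ and $\|g\|\le\min(\varepsilon_0,\varepsilon_1^2/2)$.

We decrease the radius from $r=1$ in two phases. Every radius reached is at least $h$, because $\varepsilon_i\le\theta_i$. So there are at most $\log(1/h)$ steps.

*Phase 1.* Suppose $\langle v^4\rangle_r\le\Lambda$. If $h/r>\varepsilon_0$, stop. Otherwise Lemma 3.3, rescaled, gives $|c|\le\Lambda'$ with $E(\theta_0r,c)\le e$. If $|c|\le\frac12$, then
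$$\langle v^4\rangle_{\theta_0r}^{1/4}\le\tfrac12+e^{1/2}\le1,$$
and we repeat Phase 1 at radius $\theta_0r$. If $|c|>\frac12$, we enter Phase 2 with $r_0=\theta_0r$ and $c_0=c$.

*Phase 2.* Set $r_k=\theta_1^kr_0$ and $e_k=2^{-k}e+\|g\|/\varepsilon_1$. Then $e_k\le\varepsilon_1$, $\|g\|\le\varepsilon_1e_k$ and $e_k/2\le e_{k+1}$. As long as $h/r_k\le\varepsilon_1$, Lemma 3.4 inductively gives $c_{k+1}$ with $E(r_{k+1},c_{k+1})\le e_{k+1}$ and
$$|c_{k+1}-c_0|\le C_2\big(2e+(k+1)\|g\|/\varepsilon_1\big)\le\tfrac14 .$$
The last bound keeps $c_{k+1}$ in the range required by the lemma.

The procedure ends at a radius $r\in[h,h/\min(\varepsilon_0,\varepsilon_1)]$ with $\langle v^4\rangle_r\le\max(\Lambda,(\Lambda'+2)^4)$. The claim follows. $\square$

### 3.3 The last scale

The next lemma is the only place where $d\le7$ is used. It rests on uniformly local energy estimates, in the spirit of [PZ].

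**Lemma 3.6.** *For every $C_1$ there are $N\ge1$ and $\delta_2>0$ with the following property. Let $V,g$ be smooth on $[-1,0]\times\mathbb R^d$ and spatially periodic, with any period. Suppose $LV=\Delta(V^3+g)$, $|V|\le N$ and $|g|\le\delta_2$. Suppose also that the average of $V^4$ over $(-1,0)\times B_1(x)$ is at most $C_1$ for every $x$. Then $|V(0,0)|\le N/2$.*

*Proof.* Suppose that no $\delta_2$ works for a given $N$. We show that $N$ is bounded in terms of $C_1$ and $d$.

Take counterexamples $V_n$ with $\|g_n\|\le1/n$. Duhamel's formula over a time $s=N^{-4}/4$ gives
$$|\nabla V_n|\lesssim s^{-1/4}N+s^{1/4}N^3\lesssim N^2\qquad\text{for }t\ge-\tfrac34.\tag{3.3}$$
Together with the equation, this gives equicontinuity in space and time. A subsequence converges locally uniformly to a solution $V$ of $LV=\Delta V^3$ with $|V(0,0)|\ge N/2$. Repeating the Duhamel estimate shows that all derivatives of $V$ are bounded on $[-\frac12,0]\times\mathbb R^d$. This justifies the computations below, whose constants do not depend on $N$.

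Let $\varpi=\exp(-(1+|x-x_0|^2)^{1/2})$ and $\|\varphi\|_\varpi^2=\int\varpi\varphi^2$. All bounds are uniform in $x_0$, so they give bounds on every unit cube. We use $|\partial^k\varpi|\lesssim\varpi$, and the inequalities
$$\|\nabla\varphi\|_\varpi^2\lesssim\|\varphi\|_\varpi\|\Delta\varphi\|_\varpi+\|\varphi\|_\varpi^2,\qquad\|\nabla^2\varphi\|_\varpi\lesssim\|\Delta\varphi\|_\varpi+\|\varphi\|_\varpi .$$
In Steps 1–3 we integrate a differential inequality from a starting time chosen by the mean value theorem. Put $\mu=-\Delta V+V^3$, so that $\partial_tV=\Delta\mu$.

*Step 1.* Since $\int\varpi V\Delta V^3\le\frac34\int V^4\Delta\varpi$, testing with $\varpi V$ gives
$$\tfrac d{dt}\|V\|_\varpi^2+\|\Delta V\|_\varpi^2\lesssim\int\varpi(1+V^4).$$
Hence $\sup_{t\ge-1/4}\|V\|_\varpi^2+\int_{-1/4}^0\|\Delta V\|_\varpi^2\lesssim1$.

*Step 2.* Let $\mathcal E=\int\varpi(\frac12|\nabla V|^2+\frac14V^4)$. Then
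$$\mathcal E'=\int(\varpi\mu-\nabla\varpi\cdot\nabla V)\Delta\mu\le-\tfrac12\|\nabla\mu\|_\varpi^2+C\big(\|\mu\|_\varpi^2+\|\Delta V\|_\varpi^2+\|V\|_\varpi^2\big).$$
On each unit cube, for any $\nu>0$,
$$\int\mu^2\le\nu\int|\nabla\mu|^2+C_\nu\Big(\int|\mu|\Big)^2,\qquad\Big(\int|\mu|\Big)^2\lesssim\int|\Delta V|^2+\int V^2\int V^4 .$$
Step 1 bounds $\int V^2$. Summing over cubes with the weight $\varpi$ gives
$$\mathcal E'+\tfrac14\|\nabla\mu\|_\varpi^2\lesssim\|\Delta V\|_\varpi^2+\int\varpi(1+V^4).$$
Since $\int_{-1/4}^0\mathcal E\lesssim1$, we get $\sup_{t\ge-1/8}\mathcal E+\int_{-1/8}^0\|\nabla\mu\|_\varpi^2\lesssim1$.

*Step 3.* The field $j=\nabla\mu$ solves $\partial_tj=-\Delta^2j+3\nabla(V^2\,\mathrm{div}\,j)$. Test with $\varpi j$, and use the good term $-3\int\varpi V^2(\mathrm{div}\,j)^2$ in Young's inequality. This gives
$$\tfrac d{dt}\|j\|_\varpi^2+\|\Delta j\|_\varpi^2\lesssim\|j\|_\varpi^2+\int\varpi V^2|j|^2 .$$
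On a unit cube, $H^2\subset L^4$ compactly because $d\le7$. So by Step 2,
$$\int V^2|j|^2\lesssim\|j\|_{L^4}^2\le\nu\|j\|_{H^2}^2+C_\nu\|j\|_{L^2}^2 .$$
Summing and absorbing gives $\frac d{dt}\|j\|_\varpi^2\lesssim\|j\|_\varpi^2$ on $[-\frac18,0]$. Hence $\|\nabla\mu(0)\|_\varpi\lesssim1$.

*Step 4.* Work at time $0$. By Step 2, averages of $\mu$ against translates of a fixed smooth bump are bounded. So $\mu$ is bounded in $H^1\subset L^{8/3}$ on unit cubes. Testing $-\Delta V+V^3=\mu$ with $\varpi V^5$ gives
$$\int\varpi V^8\le\int\varpi|\mu||V|^5+\tfrac16\int V^6\Delta\varpi .$$
By Young's inequality, $\int\varpi V^8\lesssim1$. On the other hand, (3.3) shows that $|V(0,\cdot)|\ge N/4$ on a ball of radius comparable to $1/N$. Thus $N^{8-d}\lesssim1$. $\square$

### 3.4 Proof of Theorem C

Let $\omega\ge\max(2,|m|)$ satisfy $\|g\|\log\omega\le\delta_3\omega^3$, where $\delta_3\le\frac12$ is a small constant. In particular $\|g\|\le\omega^3$.

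Let $Y=\|v-m\|_{\dot H^{-1}(\mathbb T^d)}^2$. By (3.2) and Young's inequality,
$$\tfrac12Y'\le-\int(v^3-m^3+g)(v-m)\le-C^{-1}\int(v-m)^4+C\omega^4 .$$
Since $Y^2\lesssim\int(v-m)^4$, ODE comparison gives $Y(t)\lesssim\omega^2$ for $t\ge\omega^{-2}$. Integrating the same inequality gives
$$\int_{t-\omega^{-2}}^t\int v^4\lesssim\omega^2\qquad\text{for }t\ge2\omega^{-2}.$$

For such $t$ and any $x_0$, the function $\omega^{-1}v(t+\omega^{-2}s,x_0+x)$ solves (3.1) with $h=1/\omega$ and forcing $\omega^{-3}g$. The average of its fourth power over $Q_1$ is at most some $\Lambda=\Lambda(d)$. For $\delta_3$ small, Proposition 3.5 applies. Since $x_0$ is arbitrary, it shows that
$$V(s,x)=\omega^{-1}v(t+\omega^{-4}s,x_0+x/\omega)$$
satisfies the integral hypothesis of Lemma 3.6. Decrease $\delta_3$ so that $\omega^{-3}\|g\|\le\delta_2$. That lemma then yields
$$|v|\le N\omega\ \text{ for }t\ge\omega^{-2}\quad\Longrightarrow\quad|v|\le N\omega/2\ \text{ for }t\ge(\omega/2)^{-2}.\tag{3.4}$$

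The conditions on $\omega$ hold for all $\omega\ge\omega_*:=C(1+|m|+(\|g\|\log(2+\|g\|))^{1/3})$. The premise of (3.4) holds for large $\omega$, because $v$ is smooth. By repeated halving it holds for every $\omega\ge\omega_*$. Take $\omega=\max(\omega_*,t^{-1/2})$. $\square$

## 4. Small scales: proof of Theorem B

Throughout, $\lambda\le1/100$, and constants do not depend on $\lambda$, $M$ or the solution. Directly from (2.1),
$$\|V\|_{\beta,\lambda',J}\lesssim\|V\|_{\beta,\lambda,J}\qquad\text{for }\lambda\le\lambda'\le10\lambda.\tag{4.1}$$
Indeed, increments at scales between $\lambda$ and $\lambda'$ are bounded by the triangle inequality.

We first prove versions at scale $\lambda$ of the product, reconstruction and Schauder estimates of [H1]. They use only the past of each point, so they hold up to a possible explosion time. Estimates of this kind also appear in [MW, CG].

### 4.1 Estimates at scale $\lambda$

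**Lemma 4.1.** $\|F\|_{\kappa,\lambda,J}\lesssim\|U\|_{\gamma,\lambda,J}^3+\|U\|_{\gamma,\lambda,J}$.

*Proof.* The supremum is bounded because $|\cdot|_\lambda$ is submultiplicative. Write $\mathcal N(U)=U^3+aU$ and $\Gamma=\Gamma_{zz'}$. Then
$$F(z)-\Gamma F(z')=\pi_{<\kappa}\big[\mathcal N(U(z))-\mathcal N(\Gamma U(z'))+\Gamma\pi_{\ge\kappa}\mathcal N(U(z'))\big].$$
For the difference of the first two terms, use $|U(z)|_r+|\Gamma U(z')|_r\lesssim(r/\lambda)^{\kappa-1}\|U\|_{\gamma,\lambda,J}$ and $\gamma+2(\kappa-1)=\kappa$. For the last term, use $|\pi_{\ge\kappa}V|_r\le(r/\lambda)^\kappa|V|_\lambda$. $\square$

**Lemma 4.2.** *Let $V\in\mathcal D^\beta$ with $\beta>0$. If $r\le5\lambda$ and $P_{2r}(z)\subset J\times\mathbb R^d$, then*
$$[\mathcal RV-\Pi_zV(z)]_{z,r}\lesssim(r/\lambda)^\beta\|V\|_{\beta,\lambda,J}.$$

*Proof.* We follow Caravenna and Zambotti [CZ]. Normalise $\|V\|_{\beta,\lambda,J}=1$. Fix a smooth $\phi$ supported in $P_{1/4}$, with integral $1$ and vanishing moments of ordinary orders $1,2,3$. With superscripts denoting scales, set
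$$\rho=\phi^2*\phi,\qquad\check\phi=\phi^{1/2}-\phi^2,\qquad\text{so that}\quad\rho^{1/2}-\rho=\phi*\check\phi .$$
Let $\varphi\in\mathcal B$, $r_n=2^{-n}r$ and $H_y=\Pi_yV(y)-\Pi_zV(z)$. By the defining property of $\mathcal R$,
$$A_n:=\int\varphi_z^r(y)H_y(\rho_y^{r_n})\,dy\longrightarrow(\mathcal RV-\Pi_zV(z))(\varphi_z^r).$$
Also $|A_0|\lesssim(r/\lambda)^\beta$, and
$$A_{n+1}-A_n=\iint\varphi_z^r(y)\,\check\phi^{r_n}(y'-y)\big[(H_y-H_{y'})+H_{y'}\big](\phi_{y'}^{r_n})\,dy\,dy'.$$
The first term is $O((r_n/\lambda)^\beta)$ by (2.1). In the second, $|H_{y'}(\phi_{y'}^{r_n})|\lesssim2^{3n}(r/\lambda)^\beta$, since all homogeneities exceed $-3$. The $y$-integral is $O(2^{-4n}r^{-d-4})$ and is supported in $y'\in P_{2r}(z)$, since $\check\phi$ annihilates cubic polynomials. Summing over $n$ proves the claim. $\square$

**Lemma 4.3.** *Suppose $LH=\Delta e+q$ near $P_2$. Assume $[e]_{0,r}\le r^{\gamma-2}$ for $r\le2$, $|q|\le1$ on $P_2$, and $[H]'_{0,2}\le1$. Then there is an affine function $\ell(x)$ with coefficients $O(1)$ such that $[H-\ell]_{0,r}\lesssim r^\gamma$ for $r\le1$.*

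*Proof.* On $P_1$ we have $H=\sum_nH_n-S*H$, where $H_n=G_n*(\Delta e+q)$. The function $S*H$ has bounded derivatives there, so Taylor's theorem handles it.

The bounds on $G_n$ give $|\partial^kH_n|\lesssim2^{n(|k|_{\mathfrak s}-\gamma)}$ on $P_{2^{-n}}$. Let $\ell_n=H_n(0)+\nabla H_n(0)\cdot x$. The coefficients of the $\ell_n$ are summable because $\gamma>1$.

If $2^{-n}\ge r$, then $|H_n-\ell_n|\lesssim r^22^{n(2-\gamma)}$ on $P_r$. If $2^{-n}<r$, move the kernel onto the test function and use $\|\Delta G_n\|_{L^1}\lesssim2^{-2n}$. This gives
$$[H_n]_{0,r}\lesssim2^{-2n}r^{\gamma-2},\qquad[\ell_n]_{0,r}\lesssim r\,2^{n(1-\gamma)}.$$
Since $1<\gamma<2$, all three bounds sum to $O(r^\gamma)$. $\square$

**Lemma 4.4.** *Let $W$ be a solution, $J=[s,t]\subset(0,T)$ and $J'=[s+\lambda^2,t]$. Then*
$$\|W\|_{\gamma,\lambda,J'}\lesssim\Omega:=\lambda^2\|F\|_{\kappa,\lambda,J}+\sup_{z\in J'\times\mathbb R^d}[w]'_{z,4\lambda}.$$

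*Proof.* Fix $z$ with time in $J'$, and let $H=w-\Pi_z\mathcal I\bar F(z)$. We have $LK=\Delta\delta+\Delta S$, and $L$ annihilates affine functions of $x$. Therefore
$$LH=\Delta e+q,\qquad e=f-\Pi_z\bar F(z),\qquad q=-\Delta S*\Pi_z\bar F(z).$$
Lemma 4.2 and (2.1) give $\lambda^2[e]_{z,r}\lesssim(r/\lambda)^{\gamma-2}\Omega$ for $r\le4\lambda$. All homogeneities in $\bar F$ are negative, so $|q|\lesssim|\bar F(z)|_1\le|\bar F(z)|_\lambda$ on $P_{4\lambda}(z)$. Also $[H]'_{z,4\lambda}\lesssim\Omega$.

Apply Lemma 4.3, centred at $z$ and rescaled by $2\lambda$. The resulting affine function must be $\Pi_z\bar W(z)$, because both approximate $H$ to order $\gamma>1$. Thus
$$|W(z)|_\lambda\lesssim\Omega,\qquad[w-\Pi_zW(z)]_{z,r}\lesssim(r/\lambda)^\gamma\Omega\quad(r\le2\lambda).\tag{4.2}$$

Now let $z,z'$ have times in $J'$, with $\|z-z'\|\le r\le\lambda$. Put $D=W(z)-\Gamma_{zz'}W(z')$. Then
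$$D=\bar D+\mathcal I\big(\bar F(z)-\Gamma_{zz'}\bar F(z')\big),$$
with $\bar D$ affine. Writing $\bar F=F-\pi_{\ge\gamma-2}F$ shows that the second term has $|\cdot|_r$-norm $O((r/\lambda)^\gamma\Omega)$.

Let $z''$ have the spatial coordinate of $z$ and the earlier of the two times. Then $P_r(z'')\subset P_{2r}(z)\cap P_{2r}(z')$. Since $\Pi_zD=\Pi_zW(z)-\Pi_{z'}W(z')$, (4.2) and (2.1) give $[\Pi_z\bar D]_{z'',r}\lesssim(r/\lambda)^\gamma\Omega$. For affine $\bar D$, the left side is comparable to $|\bar D|_r$. $\square$

### 4.2 Doubling the scale

Define $\sigma=\sigma(\lambda)$ by $\sigma^4=M\lambda^\kappa$. Then $\lambda\le\sigma^4$ and $\lambda\|\Theta\|_{\gamma,\lambda,J}\lesssim\sigma^4$.

**Proposition 4.5.** *There are constants $\varepsilon,c_*>0$ and $A\ge4$ with the following property. Suppose*
$$\lambda\le\tfrac1{100},\qquad\lambda|m|\le c_*,\qquad\sigma^\kappa\log(1/\lambda)\le c_*.\tag{4.3}$$
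*Then, for every solution and every $[s,t]\subset(0,T)$,*
$$\lambda\|W\|_{\gamma,\lambda,[s,t]}\le\varepsilon\quad\Longrightarrow\quad2\lambda\|W\|_{\gamma,2\lambda,[s+A\lambda^2,t]}\le\varepsilon .$$

*Proof.* Implicit constants here do not depend on $\varepsilon,A,c_*$. Take $\varepsilon\le\frac16$, and take $c_*$ so small that $\sigma\le1$, $\lambda\|\Theta\|_{\gamma,\lambda,[s,t]}\le\varepsilon$ and $|a|\lambda^2\le\frac14$. Lemma 4.1 gives
$$\lambda^3\|F\|_{\kappa,\lambda,[s,t]}\lesssim\varepsilon^3+\lambda^2.\tag{4.4}$$

*Step 1: the non-polynomial part is small.* Let $W^\circ=\mathcal I\bar F$ and $U^\circ=\Theta+W^\circ=U-\bar W$. Polynomials have non-negative homogeneity, so
$$\bar F=\pi_{<\gamma-2}(U^3-\bar W^3+aU^\circ).$$
It follows that
$$|W^\circ|_\lambda\le(7\varepsilon^2+|a|\lambda^2)\,|U^\circ|_\lambda\le\tfrac12\big(|\Theta|_\lambda+|W^\circ|_\lambda\big).$$
Hence
$$|W^\circ|_\lambda+|U^\circ|_\lambda\lesssim\sigma^4\lambda^{-1},\qquad|F-W_{\mathbf 1}^3\mathbf 1|_\lambda\lesssim\sigma^4\lambda^{-3}.\tag{4.5}$$
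The second bound uses $\pi_{<\kappa}\bar W^3=W_{\mathbf 1}^3\mathbf 1$ and $\lambda^2\le\sigma^4$.

*Step 2: the mollified equation.* With $\rho$ from Lemma 4.2, set $v(z)=w(\rho_z^{\sigma\lambda})$ for times in $[s+\lambda^2,t]$. This function is smooth, has mean $m$, and solves
$$Lv=\Delta(v^3+g),\qquad g(z)=f(\rho_z^{\sigma\lambda})-v(z)^3 .$$
Use Lemma 4.2, (2.1) and (4.5). Since homogeneities in $W$ exceed $-1$ and those in $F$ exceed $-3$,
$$\lambda|v-W_{\mathbf 1}|\lesssim\sigma^\gamma+\sigma+\sigma^{-1}\sigma^4,\qquad\lambda^3|f(\rho_z^{\sigma\lambda})-W_{\mathbf 1}^3|\lesssim\sigma^\kappa+\sigma^{-3}\sigma^4 .$$
As $\lambda|W_{\mathbf 1}|\le1$, we conclude that $\|g\|\lesssim\sigma^\kappa\lambda^{-3}$.

*Step 3: the large-scale bound.* By Theorem C, for times in $[s+(A-1)\lambda^2,t]$,
$$\lambda|v|\lesssim\lambda+A^{-1/2}+\lambda|m|+\big(\sigma^\kappa\log(1/\lambda)\big)^{1/3}\lesssim A^{-1/2}+c_*^{1/3}.$$

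*Step 4: return to $W$.* Let $\varphi\in\mathcal B$ with $\|\varphi\|_{C^5}\le1$. Then $\varphi^{4\lambda}-\varphi^{4\lambda}*\rho^{\sigma\lambda}$ is $O(\sigma)$ times an element of $\mathcal B$ at scale $5\lambda$. Lemma 4.2 and (2.1) give $[w]_{z,5\lambda}\lesssim\lambda^{-1}$. So for times in $[s+A\lambda^2,t]$,
$$\lambda[w]'_{z,4\lambda}\lesssim\lambda\sup_{P_{4\lambda}(z)}|v|+\sigma\lesssim A^{-1/2}+c_*^{1/3}.$$
Lemma 4.4, (4.4) and (4.1) now yield
$$2\lambda\|W\|_{\gamma,2\lambda,[s+A\lambda^2,t]}\le C\big(\varepsilon^3+A^{-1/2}+c_*^{1/3}\big).$$
Choose $\varepsilon$ with $C\varepsilon^2\le\frac12$, then $A$ large and $c_*$ small. $\square$

### 4.3 The a priori bound

Conditions (4.3) hold for all $\lambda\le\lambda_*$, where
$$\lambda_*^{-1}=C\big(|m|+M^{1/\kappa}(\log2M)^{4/\kappa^2}\big).$$
Given $t\in(0,T)$, set $\lambda=\min(\lambda_*,(t/(A+1))^{1/2})$ and $J=[A\lambda^2/2,t]$. For $\lambda_j=2^{-j}\lambda$,
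$$\lambda_j\|W\|_{\gamma,\lambda_j,J}\le\lambda_j^{1+\alpha}\|W\|_{\gamma,1,J}\to0 .$$
So the premise of Proposition 4.5 holds at some solution-dependent scale $\lambda_j$. Apply the proposition $j$ times. The total loss of time is at most $A\sum_{i\ge1}\lambda_i^2=A\lambda^2/3$. Hence
$$\|W\|_{\gamma,\lambda,[A\lambda^2,t]}\le\varepsilon/\lambda .$$
Lemmas 4.1 and 4.2 then give, for $z=(t,x)$ and $r\le\lambda$,
$$[w]_{z,r}\lesssim\lambda^{-1}(r/\lambda)^\alpha,\qquad[f]_{z,r}\lesssim\lambda^{-3}(r/\lambda)^{\alpha-2}.\tag{4.6}$$

It remains to pass to a fixed time. Let $\varphi$ be a spatial test function supported in the unit ball with $\|\varphi\|_{C^8}\le1$, and let $\varphi^r_x$ be its $L^1$-rescaling, with $r\le\lambda$. Fix a smooth function of time supported in $[-1,0]$ with integral $1$. Let $A_n$ be $w$ tested against $\varphi_x^r$ in space, and against this function rescaled to $[t-r_n^4,t]$ in time, where $r_n=2^{-n}r$.

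The difference of two consecutive time test functions has integral zero. So $A_{n+1}-A_n$ is $r_n^4$ times $\partial_tw=\Delta f-\Delta^2w$, tested against a product of the same form. By a spatial partition of unity, such a product is a bounded average of elements of $\mathcal B$ at scale $r_n$. Hence (4.6) gives $|A_0|\lesssim\lambda^{-1}(r/\lambda)^\alpha$ and
$$|A_{n+1}-A_n|\lesssim r_n^4\Big(r^{-2}\lambda^{-3}(r_n/\lambda)^{\alpha-2}+r^{-4}\lambda^{-1}(r_n/\lambda)^\alpha\Big)\lesssim2^{-n}\lambda^{-1}(r/\lambda)^\alpha .$$
The convergence is locally uniform in $t$. Therefore $w(t)(\varphi_x^r)$ is continuous in $t$, and
$$|w(t)(\varphi_x^r)|\lesssim\lambda^{-1}(r/\lambda)^\alpha\le\lambda^{-1}r^\alpha .$$
For $r\in(\lambda,1]$, a partition of unity at scale $\lambda$ gives the bound $C\lambda^{-1}$. Thus $\|w(t)\|_{\mathcal C^\alpha}\lesssim\lambda^{-1}$, which is the estimate of Theorem B.

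## 5. Global existence and proof of Theorem A

We use the following form of the local theory [H1, Theorem 7.8, Proposition 7.11, Corollary 7.12].

**(LT)** Let $\eta\in(-1,\kappa-1)$. For every admissible model, smooth $b$ and $w_0\in\mathcal C^\eta$, equation (1.2) has a unique maximal solution on an interval $[0,T^*)$. It satisfies (2.2) on $(0,T^*)$. If $T^*<\infty$, then $\|w(t)\|_{\mathcal C^\eta}$ is unbounded as $t\uparrow T^*$. Before $T^*$, the solution depends continuously on the model, $b$ and $w_0$.

To put (1.2) in the form treated there, write $w=m+\Delta\psi$. Then $L\psi$ is a cubic polynomial in $\Phi+b+m+\Delta\psi$. The symbols for integration against $G$ are supplied by the extension theorem [H1, Theorem 5.14]. In the weighted spaces of [H1], the nonlinearity maps $\mathcal D^{\gamma+2,\eta+2}$ to $\mathcal D^{\kappa,3\eta}$. The required inequalities are $3\eta>-4$, $\eta+2<3\eta+4$ and $\gamma+2<\kappa+4$, and all three hold.

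Since $\alpha>\eta$, the estimate of Section 4.3 excludes $T^*<\infty$. This completes the proof of Theorem B. $\square$

**Proof of Theorem A.** Choose an irrational $\kappa<\frac12$ close to $\frac12$, with $\kappa-1>\eta$ and $2\kappa>p$. Set $\Phi=G*\zeta$, and let $b$ be a smooth solution of $Lb=-S*\zeta$. In the conservative case $S*\zeta$ has spatial mean zero, and we take $b$ stationary with spatial mean zero. Then $w$ and $u$ have the same mean.

In all three cases $\Phi$ is continuous in time with values in $\mathcal C^{\kappa-1}$. Let $\zeta_\nu$ be a spatially even mollification of $\zeta$. By [BHZ, CH], its BPHZ lifts converge in probability to a stationary admissible model. By [BCCH], the corresponding solutions solve
$$Lu_\nu=\Delta\big(u_\nu^3+(a-C_\nu)u_\nu\big)+\zeta_\nu$$
for deterministic constants $C_\nu$. The renormalised solution is by definition $u=\Phi+b+w$, where $w$ solves (1.2) for the limiting model.

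Theorem B applies to every realisation of this model, which proves part 1. By the continuity in (LT), $u_\nu\to u$ in probability on every bounded time interval.

For part 2, apply Theorem B on $(\max(t-1,0),t+1)$. Let $M_t$ be the size of the model on that interval, as described after (2.1). Then the stated bound holds with
$$Y_t=\|\Phi(t)+b(t)\|_{\mathcal C^\eta}+CM_t^{1/\kappa}(\log2M_t)^{4/\kappa^2}.$$
Each component whose $n$-th root enters $M_t$ is a polynomial of degree at most $n$ in the Gaussian noise. By hypercontractivity, its model norm has $L^q(\mathbb P)$ norm $O(q^{n/2})$. So $M_t$ has Gaussian tails, uniformly in $t$ by stationarity. The first term of $Y_t$ has Gaussian tails too. Since $p<2\kappa$, we get $\sup_t\mathbb E\exp(Y_t^p)<\infty$.

Finally, the solution is a Markov process on the closure of the smooth functions in $\mathcal C^\eta$; see [HM]. It is Feller by (LT) and part 1. The bound just proved, with an exponent $\eta'\in(\eta,-\frac12)$, shows that the laws of $u(t)$, $t\ge1$, are tight. The Krylov–Bogoliubov theorem gives an invariant probability measure for each value of the conserved mean. $\square$
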